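\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist{nosep,topsep=1ex}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title{Deterministic Almost-Linear Directed Mincut and\\ the Complexity of Second (s,t)-mincut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a directed weighted graph with $n$ vertices and $m$ edges. Baswana, Bhanja, and Roy [ESA 2025] stated that an $(s,t)$-cut of second minimum capacity can be found by a randomized algorithm with $\Ot(\sqrt n)$ maximum flows, through a reduction to global mincut. Fleischmann, Li, Saranurak, and Wang [2026] gave a randomized almost-linear time algorithm for global mincut, and inferred the same bound for second $(s,t)$-mincut. We prove the following.

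\noindent\textbf{1. Global mincut:} A global mincut of a directed graph with real capacities can be computed \emph{deterministically} by maximum flows on graphs of total size $\Ot(m)$. For polynomially bounded integer capacities this takes $m^{1+o(1)}$ time. The previous deterministic bound was $\Ot(mn)$.

\noindent\textbf{2. Second (s,t)-mincut:} The known reduction to global mincut mishandles one case. Up to maximum flows of total size $\Ot(m)$, the problem is deterministically equivalent to finding the lightest edge in the transitive reduction of a DAG. In particular, it is solvable in deterministic almost-linear time whenever there are at most $2^{n^{o(1)}}$ $(s,t)$-mincuts.

\noindent\textbf{3. Lower bound:} An almost-linear bound for all graphs is unlikely. Time $\Oh(m^{9/8-\epsilon})$ would give an exponential speedup for the satisfiability of branching programs, including CNF formulas of unbounded width. Time $\Oh(m^{3/2-\epsilon})$ would give one for a $\forall\exists$ version of that problem.
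\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a directed graph with $n$ vertices, $m\ge n$ edges, positive edge capacities, a source $s$, and a sink $t$. The \emph{capacity} $c(C)$ of a set $C\subseteq V$ is the total capacity of the edges leaving it. A \emph{global mincut} minimizes $c(C)$ over all nonempty proper subsets of $V$. An \emph{$(s,t)$-cut} is a set that contains $s$ and not $t$. We write $\lambda$ for the least capacity of an $(s,t)$-cut, and call the cuts attaining it \emph{$(s,t)$-mincuts}. A \emph{second $(s,t)$-mincut} has the least capacity among the $(s,t)$-cuts of capacity greater than $\lambda$.

We discuss each problem in turn, with its history and our result. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $m$.

\subsection{Deterministic Algorithm for Directed Global Mincut}
Hao and Orlin \cite{HO} compute a global mincut deterministically in $\Ot(mn)$ time, and Gabow \cite{Gab} does better on unweighted graphs of small connectivity. To our knowledge, every later improvement for weighted directed graphs is randomized. Cen et al.\ \cite{CLN} use $\Ot(\sqrt n)$ maximum flows. Almost-linear time approximations followed \cite{JLSW,Qua,Mos}. Recently, Fleischmann, Li, Saranurak, and Wang \cite{FLSW} obtained an exact Monte Carlo algorithm for polynomially bounded integer capacities. It samples arborescences and uses maximum flows of total size $\Ot(m)$. We reach this bound without randomness, by a different method and with a larger power of the logarithm.

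\begin{theorem}[Deterministic global mincut]\label{thm:global}
A global mincut of a directed graph with positive real capacities can be computed deterministically using maximum flow computations on graphs with $\Oh(m\log^{13}m)$ edges in total, and $\Ot(m)$ further operations. For polynomially bounded integer capacities, the running time is $m^{1+o(1)}$.
\end{theorem}

\subsection{Second (s,t)-mincut: Algorithm \& Equivalence}
The second $(s,t)$-mincut problem goes back to Vazirani and Yannakakis \cite{VY}. Baswana, Bhanja, and Roy \cite{BBR} gave a reduction from it to one maximum flow and global mincut. With \cite{CLN}, this yields their main theorem, a bound of $\Ot(\sqrt n)$ maximum flows. The same reduction underlies the almost-linear bound stated in \cite{FLSW}.

The reduction considers the DAG $\D$ of Picard and Queyranne \cite{PQ}, which represents all $(s,t)$-mincuts (see Section~\ref{sec:prelim}). It is valid when some second $(s,t)$-mincut splits a node of $\D$. In the remaining case it uses the lightest edge of $\D$, and this can give a wrong answer (Appendix~\ref{app:limit}). The following notion is needed instead.

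\begin{definition}[Essential edge]
An edge $(u,v)$ of a DAG without parallel edges is \emph{essential} if it is the only path from $u$ to $v$, that is, if it belongs to the transitive reduction.
\end{definition}

\begin{theorem}[Second $(s,t)$-mincut]\label{thm:second}
The following hold deterministically for real capacities.
\begin{enumerate}
\item A second $(s,t)$-mincut can be computed, or shown not to exist, using maximum flows of total size $\Ot(m)$, $\Ot(m)$ further operations, and one search for the lightest essential edge of $\D$.
\item This search takes $\min\{\Ot(m\tau),\,n^{\omega+o(1)}\}$ time. Here $\omega$ is the matrix multiplication exponent and $\tau$ is the size of a largest antichain of $\D$. If $G$ has $N$ $(s,t)$-mincuts, then $\tau\le\log_2(N+2)$.
\item Finding the lightest essential edge of a DAG reduces in linear time to second $(s,t)$-mincut.
\end{enumerate}
\end{theorem}

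Thus, in the case that the reduction of \cite{BBR} covers, $\Ot(\sqrt n)$ maximum flows and randomness are replaced by maximum flows of total size $\Ot(m)$ and no randomness.

\subsection{A Polynomial Lower Bound for Second (s,t)-mincut}
One would like to remove $\tau$ from Theorem~\ref{thm:second}. Our last result gives evidence that this is impossible.

\begin{theorem}[Conditional lower bound]\label{thm:lower}
Suppose that, given a directed graph with capacities in $\{1,2\}$ and a maximum $(s,t)$-flow, one can decide in $\Oh(m^\gamma)$ time whether an $(s,t)$-cut of capacity $\lambda+1$ exists. Then there is $\delta=\delta(\gamma)>0$ such that the following hold for deterministic branching programs $\Pi$ of polynomial size on $\nu$ variables.
\begin{enumerate}
\item If $\gamma<9/8$, the satisfiability of $\Pi$ can be decided in $\Oh(2^{(1-\delta)\nu})$ time.
\item If $\gamma<3/2$, the sentence $\forall x\in\{0,1\}^{2\nu/3}\ \exists y\in\{0,1\}^{\nu/3}\ \Pi(x,y)$ can be decided in $\Oh(2^{(1-\delta)\nu})$ time.
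\end{enumerate}
The same conclusions follow from an $\Oh(m^\gamma)$ time algorithm for second $(s,t)$-mincut in undirected graphs. If the assumed algorithm is randomized, so are the resulting ones.
\end{theorem}

A CNF formula of any clause width is a branching program. So item~1 rules out almost-linear time unless unrestricted CNF-SAT has a $(2-\epsilon)^\nu$ algorithm. The refutations of ETH and SETH announced in October 2026 concern bounded clause width, and are not known to give such an algorithm \cite{KPS}. Under this hypothesis, the linear time bound for $(\lambda+1)$ cuts in directed multi-graphs \cite[Theorem~3]{BBR} and the almost-linear bound for second $(s,t)$-mincut in \cite{FLSW} cannot hold. The global mincut theorem of \cite{FLSW} is unaffected.

\begin{remark}
Item 2 rests on a less standard hardness assumption. Under it, the bound of $\Ot(\sqrt n)$ maximum flows admits no polynomial improvement valid for all graphs. We do not prove that this bound is attainable for all graphs. Theorem~\ref{thm:second} attains it when $\tau\le\sqrt n$ or $m\ge n^{\omega-1/2+\epsilon}$, and the other cases remain open.
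\end{remark}

\section{Organization of this Paper}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains the ideas and their origins. Complete proofs follow the references. Appendix~\ref{app:limit} describes the gap in the existing reduction. Appendices~\ref{app:sources} and~\ref{app:global} prove Theorem~\ref{thm:global}. Appendices~\ref{app:second} and~\ref{app:lower} prove Theorems~\ref{thm:second} and~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}
We use the following notation.
\begin{itemize}
\item $c(Y,W)$ is the total capacity of the edges from $Y$ to $W$, and $c_H(C)$ is the capacity of $C$ in a graph $H$.
\item $d(X)=c(V\setminus X,X)$. This function is submodular.
\item $\vol(v)$ is the number of edges entering $v$.
\item All vectors are nonnegative and indexed by vertices. For a vector $b$, we write $b(X)$ for its sum over $X$, $|b|$ for its total, and $b_X$ for its restriction to $X$.
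\item SCC stands for strongly connected component.
\end{itemize}

\begin{theorem}[\cite{vdB}]\label{thm:flow}
An integral maximum flow in a directed graph with $m$ edges and polynomially bounded integer capacities can be computed deterministically in $m^{1+o(1)}$ time. Larger integer capacities cost an extra factor polynomial in their bit length.
\end{theorem}

\subsection{A DAG representing all (s,t)-mincuts}
Let $f$ be a maximum $(s,t)$-flow, and let $G^f$ be its residual graph, without edges of capacity zero. Flow conservation gives $c_{G^f}(C)=c(C)-\lambda$ for every $(s,t)$-cut $C$ (see \cite{BBR}).

\paragraph*{Construction of $H$ and $\D$:} Let $\Lambda$ be one more than the total capacity of $G^f$. Obtain $H$ from $G^f$ by adding edges $(v,s)$ and $(t,v)$ of capacity $\Lambda$ for every $v$, omitting loops. Obtain $\D$ from $H$ by contracting each SCC into a node and merging parallel edges, adding their capacities. Apart from the added edges, this is the DAG of \cite{PQ}.

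No added edge leaves a set $C$ if and only if $C$ is $\emptyset$, $V$, or an $(s,t)$-cut. This gives the following lemma.

\begin{lemma}\label{lem:H}
The sets of capacity zero in $H$ are $\emptyset$, $V$, and the $(s,t)$-mincuts of $G$. Let $C$ have the least positive capacity in $H$. If $c_H(C)<\Lambda$, then $C$ is a second $(s,t)$-mincut of $G$. Otherwise $G$ has none.
\end{lemma}

\section{An Overview of Our Results and Techniques}\label{sec:overview}

\subsection{Deterministic Algorithm for Directed Global Mincut}
It suffices to fix a root $r$ and find a nonempty set $X^*\subseteq V\setminus\{r\}$ minimizing $d$. Scale the capacities so that $1\le d(X^*)<2$. Quanrud's \emph{shrink-wrapping} \cite{Qua} finds $X^*$ quickly if, for some $k$, two conditions hold. We know $\Ot(m/k)$ terminals, one of which lies in $X^*$. Also, every set $X$ avoiding the root satisfies $\vol(X)\le\Ot(k)\,d(X)$. Quanrud meets the first condition by sampling and the second by adding edges, which makes the algorithm randomized and approximate.

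We meet both conditions with one object. For each $i$, we compute a set $S_i$ of $\Ot(m/2^i)$ \emph{sources} such that every $X$ avoiding $S_i$ and $r$ has $\vol(X)\le\Ot(2^i)\,d(X)$. For some $i$, the set $X^*$ meets $S_{i-1}$ and avoids $S_i$. We then contract $S_i$ into the root and take $S_{i-1}$ as the terminals. Li and Panigrahi \cite{LP} also use a sequence of ever smaller terminal sets, for undirected graphs.

The main work is to find few sources that can serve a given demand by a flow of polylogarithmic congestion. We move the demand against the edges until it is stuck in some set $Z$. In $Z$, we recursively find sources for a larger, evenly spread demand, and keep a small fraction of them. If $Z$ were an expander, any fraction would serve the true demand. We do not certify expansion. We test our particular choice with one maximum flow, and a failed test reveals a sparse balanced cut of $Z$. All such cuts are remembered across recursive calls, which lets us bound the total cost of the failures.

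The levels of removed edges are inspired by directed expander hierarchies \cite{BBST,JLSW}, and our vertex weights by boundary-linkedness \cite{GRST}. However, no expander decomposition is computed.

\subsection{Second (s,t)-mincut and the Lower Bound}
A set of least positive capacity in $H$ either splits an SCC or is left by a single essential edge of $\D$. Theorem~\ref{thm:global} handles the first case. The second case can express the question of whether \emph{all} pairs in a given list are connected by paths in a DAG.

To show that this question is hard, we use layered graphs in which convexity forces a path to repeat one step vector. They originate with Hesse \cite{Hes}, and our version follows the alternation products of \cite{LVWX,VXX}. Such a path can reread its step vector many times although no vertex stores it. It can therefore simulate a branching program. The use of branching programs as a source of hardness is due to Abboud et al.\ \cite{AHVW}.

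\appendix

\section{A Gap in the Existing Reduction}\label{app:limit}
In the subsection ``Extension to General Graphs'' of \cite{BBR}, a second $(s,t)$-mincut that splits no node of the DAG is said to be computable in $\Oh(m)$ time from the DAG's lightest edge.

Take vertices $s,t,u,x,v$. Let the edges $(s,t)$, $(u,x)$, $(x,v)$, $(u,v)$ have capacities $100$, $10$, $10$, $1$. Then $\lambda=100$, every node of the DAG is a single vertex, and its lightest edge is $(u,v)$. For $B\subseteq\{u,x,v\}$,
\[
c(\{s\}\cup B)-\lambda=\begin{cases}10&\text{if }B=\{x\}\text{ or }B=\{u,v\},\\ 11&\text{if }B=\{u\}\text{ or }B=\{u,x\},\\ 0&\text{otherwise.}\end{cases}
\]
So the second minimum capacity is $\lambda+10$, and the lightest edge leaves no second $(s,t)$-mincut. The proofs of Theorems 1, 2(1), and 3 of \cite{BBR} rely on this step.

\section{Computing a Small Set of Sources}\label{app:sources}
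Fix a root $r$ and let $U=V\setminus\{r\}$. Throughout this section we assume that
\begin{equation}\label{eq:conn}
d(X)\ge1\quad\text{for every nonempty }X\subseteq U.
\end{equation}
In particular, $\vol(v)\ge1$ for $v\in U$. Let $L=\lceil\log_2m\rceil$, and let $\theta$ be the largest power of two not exceeding $1/(4L)$. For $0\le j\le L$, put
\[
\phi=\theta/8,\qquad \beta=128/\theta^6,\qquad \kappa=\beta/\theta,\qquad \eta_j=2^{j-L},\qquad \alpha_j=1-2(L-j)\theta\in[\tfrac12,1].
\]

For $Z\subseteq U$ and vectors $a,b$, let $F_Z(a,b)$ be the maximum flow value in the following network. Take $G[Z]$ with its capacities multiplied by $\kappa$, and let each $v\in Z$ supply at most $a(v)$ and absorb at most $b(v)$. By the Maxflow-Mincut Theorem,
\begin{equation}\label{eq:F}
F_Z(a,b)=\min_{Z=Y\sqcup W}\ \bigl(\kappa\,c(Y,W)+b(Y)+a(W)\bigr).
\end{equation}
A vector $y$ supported on $Z$ \emph{fits $b$ in $Z$} if $F_Z(y,b)=|y|$. If $y$ fits, then so does every smaller vector, by discarding flow paths.

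\subsection{The Procedure Concentrate}
Every edge $e$ has a label $\ell(e)\in\{0,\dots,L-1,\infty\}$, initially $\infty$. The labels are shared by all recursive calls. An edge is \emph{$j$-alive} if $\ell(e)>j$. To \emph{kill} a $j$-alive edge at level $j$ is to set its label to $j$. Killed edges remain in $G$ and are still available in the networks defining $F_Z$. Let $d_j(X)$ be the capacity of the $j$-alive edges entering $X$. The \emph{weight} of $v\in U$ is
\[
w(v)=\vol(v)+\sum_{e\text{ enters }v,\ \ell(e)<\infty}c(e)/\eta_{\ell(e)}.
\]
Killing edges never decreases a weight. At all times,
\begin{equation}\label{eq:dj}
d_{j+1}(X)\le d_j(X)\qquad\text{and}\qquad d(X)\le d_j(X)+\eta_jw(X).
\end{equation}

\paragraph*{Procedure \textsc{Concentrate}$(j,X,b)$:} The input is a level $j$, a set $X\subseteq U$, and a demand $b$ on $X$, of which the call keeps its own copy. If $j=L$, return the restriction of $b$ to $\{v:b(v)\ge1\}$. Otherwise set $A=X$ and repeat the following iteration while $A\ne\emptyset$. To \emph{retire} $Z$ is to remove it from $A$ and end the iteration.
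\begin{enumerate}
\item Let $Q$ be an SCC of the graph of $j$-alive edges on $A$ that has no $j$-alive edge to $A\setminus Q$.
\item Take the $j$-alive edges with tail in $A$ and head in $Q$, with capacities multiplied by $\kappa$. Let $A\setminus Q$ have unlimited supply, and let each $v\in Q$ absorb at most $b(v)$. Let $Z\subseteq Q$ be the sink side of a minimum cut. In this network, find a flow that avoids $Z$ and meets the whole demand of $Q\setminus Z$. For each $u\in A\setminus Q$, add to $b(u)$ the amount that $u$ sends. Set $b$ to zero on $Q\setminus Z$, and remove $Q\setminus Z$ from $A$.
\item Let $M=b(Z)$. If $M\le\beta d_j(Z)+\eta_jw(Z)$, set $y^Z=0$ and retire $Z$.
\item Let $a=4\eta_jw_Z$. If $F_Z(a,b)<\theta M$, take a minimizer $(Y,W)$ in \eqref{eq:F}, set $y^Z=\textsc{Concentrate}(j+1,W,b_W)$, and retire $Z$.
\item Let $b'=8a/\theta$ and $y'=\textsc{Concentrate}(j+1,Z,b')$. Form $y''$ by taking entries of $y'$ in decreasing order until their sum reaches $2\phi M$. If the sum exceeds $4\phi M$, only one entry was taken; lower it to the power of two in $[2\phi M,4\phi M)$. If $F_Z(y'',b)\ge(1-\theta)|y''|$, let $y^Z$ list the amounts supplied in a maximum flow, and retire $Z$.
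\item Otherwise the iteration \emph{fails}. Take a minimizer $(Y,W)$ in \eqref{eq:F} for $F_Z(y'',b)$. Kill at level $j$ every $j$-alive edge that enters $Z$ or goes from $Y$ to $W$. The set $Z$ stays in $A$.
\end{enumerate}
When $A$ is empty, return the sum $y$ of the vectors $y^Z$ over the retired sets.

\medskip
The flow required in Step 2 exists. A maximum flow meets the whole demand on the source side $Q\setminus Z$ and sends nothing from $Z$ to that side, so its paths ending in $Q\setminus Z$ avoid $Z$. A second maximum flow computation finds such a flow. Moreover, comparing the minimum cut with the cut given by $Z=\emptyset$ shows that
\begin{equation}\label{eq:push}
\text{the $j$-alive edges from $A\setminus Z$ to $Z$ have capacity at most $M/\kappa$,}
\end{equation}
where $A$ is taken at the start of the iteration.

\subsection{Analysis of the Procedure}
\begin{lemma}\label{lem:main}
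Every call \textsc{Concentrate}$(j,X,b)$ terminates and at most doubles $w(X)$. With $b$, $d_j$, and $w$ taken at the start of the call, its output $y$ satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item $y$ fits $b$ in $X$.
\item $|y|\ge\alpha_j\phi\,|\supp y|$.
\item $|y|\ge\phi\,\bigl(\alpha_j|b|-\beta d_j(X)-2\eta_jw(X)\bigr)$.
\end{enumerate}
Moreover, the sum of $\vol(Z)$ over all failures in the call and its descendants is at most $16\,w(X)/\theta^5$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. For $j=L$, we have $y\le b$, every nonzero entry of $y$ is at least $1$, and $|y|\ge\max\{0,|b|-w(X)\}$. All claims follow.

Let $j<L$. Deeper calls assign only labels greater than $j$, so they do not change which edges are $j$-alive. When we discuss an iteration, $w$ denotes the weights at its start.

\medskip\noindent\textbf{Step 5 is well defined.} Suppose an iteration reaches Step 5. Then $Z\ne\emptyset$ and $|a|\ge F_Z(a,b)\ge\theta M$. Together with \eqref{eq:conn} and \eqref{eq:dj}, this gives
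\begin{equation}\label{eq:M}
1\le d(Z)\le\beta d_j(Z)+\eta_jw(Z)<M\le 4\eta_jw(Z)/\theta=|b'|/8.
\end{equation}
Hence $\beta d_{j+1}(Z)\le|b'|/8$. Also $2\eta_{j+1}w(Z)=|a|\le|b'|/8$. By (iii) at level $j+1$, we get $|y'|\ge\phi|b'|/4\ge2\phi M$. So $y''$ exists, fits $b'$ in $Z$, and satisfies
\begin{equation}\label{eq:y}
\theta M/4\le|y''|\le\theta M/2.
\end{equation}
Keeping the largest entries does not lower the average nonzero entry, and a lowered entry is at least $2\phi M\ge\phi$. Therefore $|y''|\ge\alpha_{j+1}\phi\,|\supp y''|$.

\medskip\noindent\textbf{A failure finds a balanced and cheap cut.} In Step 6,
\begin{equation}\label{eq:fail}
\kappa\,c(Y,W)+b(Y)+y''(W)<(1-\theta)|y''|.
\end{equation}
Since $y''$ fits $b'$, we have $\kappa\,c(Y,W)+b'(Y)+y''(W)\ge|y''|$. Hence $b'(Y)>\theta|y''|\ge\theta^2M/4$. Since $F_Z(a,b)\ge\theta M$, we have $\kappa\,c(Y,W)+b(Y)+a(W)\ge\theta M$. Hence $a(W)>\theta M/2$. Substituting $b'=32\eta_jw_Z/\theta$, $a=4\eta_jw_Z$, and $M>\eta_jw(Z)$ gives
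\begin{equation}\label{eq:bal}
\min\{w(Y),w(W)\}>\theta^3w(Z)/128.
\end{equation}
By \eqref{eq:M}--\eqref{eq:fail}, the killed edges have capacity at most $M/\beta+M/\kappa\le8\eta_jw(Z)/(\theta\beta)$. Thus
\begin{equation}\label{eq:inc}
\text{Step 6 raises the total weight by at most }8w(Z)/(\theta\beta)=\theta^5w(Z)/16.
\end{equation}

\medskip\noindent\textbf{The total cost of failures.} Consider the graph of all $j$-alive edges on $U$. Before a failure, $Z$ lies in one SCC of this graph. Afterwards no $j$-alive edge enters $Z$ or $W$, so every SCC meeting $Z$ lies inside $Y$ or inside $W$. Both sets are nonempty by \eqref{eq:bal}. So each failure splits an SCC, while every other iteration shrinks $A$. The call therefore terminates.

These facts about failures hold equally at the deeper levels. Let $w^*$ denote the weights at the end of the call. Let $\Phi$ be the sum of $w(Z)$ over all failures in the call and its descendants. For each such failure, mark the vertices of whichever of $Y$ and $W$ has fewer vertices. By \eqref{eq:bal}, the marked set has $w^*$-weight at least $\theta^3w(Z)/128$. When a vertex is marked, its SCC at the level of the failure loses at least half of its vertices. Killed edges never revive, so a vertex is marked at most $L$ times at each of $L$ levels. All marked vertices lie in $X$. Therefore
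\[
\Phi\le 128L^2w^*(X)/\theta^3\le8w^*(X)/\theta^5.
\]
By \eqref{eq:inc}, the weight of $X$ grows by at most $\theta^5\Phi/16\le w^*(X)/2$ during the call. So it at most doubles. The last claim of the lemma follows because $\vol\le w$.

\medskip\noindent\textbf{Proof of (i).} Let $b$ be the initial demand and $b^*$ the final one. The flows of Step 2 together have net inflow $b-b^*$ at the vertices. Each $y^Z$ fits $b^*$ in $Z$, by induction in Step 4 and by construction in Step 5. The corresponding flows together have net inflow $z-y$ for some $0\le z\le b^*$.

A flow of Step 2 uses only edges with head in $Q\setminus Z$, and the flow for a retired set $Z$ uses only edges with head in $Z$. All these head sets are disjoint. So the sum of all the flows lies in $G[X]$ and respects the capacities $\kappa c$. It routes the supply $y+(b^*-z)$ to the demand $b$. Hence $y$ fits $b$ in $X$.

\medskip\noindent\textbf{Proof of (ii).} Each $y^Z$ satisfies $|y^Z|\ge(1-\theta)\alpha_{j+1}\phi\,|\supp y^Z|$, and $(1-\theta)\alpha_{j+1}\ge\alpha_j$.

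\medskip\noindent\textbf{Proof of (iii).} We claim that every retired set $Z$ satisfies
\begin{equation}\label{eq:Z}
|y^Z|\ge\phi\,\bigl((\alpha_{j+1}-\theta)M-\beta d_j(Z)-\eta_jw(Z)\bigr).
\end{equation}
In Step 3, the right side is at most zero. In Step 5, $|y^Z|\ge2(1-\theta)\phi M\ge\phi M$. In Step 4, induction and $d_{j+1}(W)\le d_j(Z)+c(Y,W)$ give
\[
|y^Z|/\phi\ \ge\ \alpha_{j+1}b(W)-\beta d_{j+1}(W)-a(W)\ \ge\ \alpha_{j+1}M-\beta d_j(Z)-\bigl(b(Y)+\kappa\,c(Y,W)+a(W)\bigr).
\]
The last bracket equals $F_Z(a,b)<\theta M$. This proves \eqref{eq:Z}.

At the start of any iteration, no $j$-alive edge goes from $X\setminus A$ to $A$. Indeed, $Q$ has no such edge to $A\setminus Q$, and whenever $Z$ stays in $A$, the edges entering it are killed. So by \eqref{eq:push}, $d_j(Z)$ is at most $M/\kappa$ plus the $j$-alive capacity entering $Z$ from outside $X$.

Now sum over the retired sets, which are disjoint. Step 2 preserves the total demand, so $\sum M=|b|$. It follows that $\beta\sum d_j(Z)\le\beta d_j(X)+\theta|b|$. Also $\sum w(Z)\le w^*(X)$, which is at most twice the initial weight of $X$. Since $\alpha_j=\alpha_{j+1}-2\theta$, summing \eqref{eq:Z} gives (iii).
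\end{proof}

\begin{lemma}\label{lem:time}
If all labels are initially $\infty$, then \textsc{Concentrate}$(0,X,b)$ uses maximum flows of total size $\Oh(mL^6)$ and $\Ot(m)$ further operations.
\end{lemma}
\begin{proof}
A call keeps the SCCs of $A$ in topological order and takes the last one as $Q$. After a failure, it computes the SCCs of $Z$ and appends them. So, apart from recursion, an iteration needs at most four maximum flows of size $\Oh(\vol(Q))$ and $\Ot(\vol(Q))$ other operations.

Let $N_j$ be the sum of $\vol(X)$ over the calls at level $j$, and $I_j$ the sum of $\vol(Q)$ over their iterations. A vertex of $Q$ leaves $A$ unless it lies in the set $Z$ of a failure. Hence $I_j$ is at most $N_j$ plus the volume of the failures at level $j$. An iteration makes at most one recursive call, on a subset of $Q$, so $N_{j+1}\le I_j$. By Lemma~\ref{lem:main}, every $N_j$ and $I_j$ is at most $m+16m/\theta^5=\Oh(mL^5)$. Summing over the levels completes the proof.
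\end{proof}

\subsection{Serving the Whole Demand}
\begin{lemma}[Small source set]\label{lem:sources}
There is $K=\Oh(L^9)$ with the following property. Under \eqref{eq:conn}, given a vector $b$ on $U$ with $|b|\le m$, one can compute $S\subseteq U$ such that $|S|\le2|b|/\phi$ and
\[
b(X)\le K\,d(X)\quad\text{for every }X\subseteq U\setminus S.
\]
This uses maximum flows of total size $\Oh(mL^8)$ and $\Ot(m)$ further operations.
\end{lemma}
\begin{proof}
Start with $S=\emptyset$ and work in rounds. In each round, compute a maximum flow from $r$ to the current demand $b$ with capacities $4\beta c$. Let $X\subseteq U$ be the sink side of a minimum cut. As in Step 2, the root can serve all the demand outside $X$, and $4\beta d(X)\le b(X)$. Serve that demand and delete it. Stop if $X=\emptyset$.

Otherwise $|b|=b(X)\ge4\beta\ge16$ by \eqref{eq:conn}. Reset all labels to $\infty$ and let $y=\textsc{Concentrate}(0,X,b)$. Since $2\eta_0w(X)\le2$, Lemma~\ref{lem:main}(iii) gives
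\[
|y|\ge\phi\,(|b|/2-|b|/4-2)\ge\phi|b|/8.
\]
Route $y$ into $b$ using (i), subtract the delivered amounts from $b$, and add $\supp y$ to $S$.

Each round but the last starts with $|b|\ge16$ and multiplies $|b|$ by at most $1-\phi/8$. So there are $\Oh(L^2)$ rounds, and Lemma~\ref{lem:time} bounds the cost. The totals $|y|$ sum to at most the initial $|b|$, so (ii) bounds $|S|$. Finally, each round uses capacities at most $(4\beta+\kappa)c$. Thus the initial demand is served from $S\cup\{r\}$ within capacities $Kc$, for $K=\Oh(\kappa L^2)=\Oh(L^9)$. The demand of a set avoiding $S\cup\{r\}$ must arrive through its entering edges.
\end{proof}

\section{Computing a Global Mincut}\label{app:global}
Let $\mu$ be the minimum of $d(X)$ over nonempty $X\subseteq U$, and fix a minimizer $X^*$. The following procedure is the shrink-wrapping of \cite{Qua}.

\paragraph*{Procedure \textsc{Wrap}$(A,T)$:} Stop if $T=\emptyset$. Otherwise let $Y$ be the inclusion-maximal minimizer of $\psi(Y)=d(Y)-2|Y\cap T|$ over $Y\subseteq A$. If $|T|=1$, report $Y$ unless it is empty. If $|T|>1$, split $T$ into halves $T_1,T_2$ and call \textsc{Wrap}$(Y,T_1)$ and \textsc{Wrap}$(Y,T_2)$.

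\medskip
To find $Y$, contract $V\setminus A$ into a source and let each vertex of $T\cap A$ absorb $2$ units. Then $Y$ is the largest sink side of a minimum cut. This takes one maximum flow of size $\Oh(\vol(A))$.

\begin{lemma}\label{lem:wrap}
If $\mu<2$, $X^*\subseteq A$, and $X^*\cap T\ne\emptyset$, then \textsc{Wrap}$(A,T)$ reports a set $Y$ with $d(Y)=\mu$.
\end{lemma}
\begin{proof}
We first show that $\psi(X^*\cap Y)\ge\psi(X^*)$. If $X^*\cap Y$ is empty, this holds because $\psi(X^*)\le\mu-2<0$. Otherwise $d(X^*\cap Y)\ge\mu$, and $X^*\cap Y$ has no more terminals than $X^*$. Submodularity now gives $\psi(X^*\cup Y)\le\psi(Y)$, so $X^*\subseteq Y$ by maximality. If $|T|>1$, the hypothesis passes to one of the two recursive calls. If $|T|=1$, then $d(Y)-2=\psi(Y)\le\psi(X^*)=\mu-2$.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose $\mu\ge1$. Using maximum flows of total size $\Oh(mL^{12})$ and $\Ot(m)$ further operations, one can either find a nonempty $X\subseteq U$ with $d(X)=\mu$ or conclude that $\mu\ge2$.
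\end{lemma}
\begin{proof}
For $0<i<L$, let $S_i$ be the set given by Lemma~\ref{lem:sources} for the demand $2^{-i}\vol$. Let $S_0=U$ and $S_L=\emptyset$. For every $0\le i\le L$,
\begin{equation}\label{eq:S}
|S_i|\le2^{1-i}m/\phi\qquad\text{and}\qquad\vol(X)\le2^iK\,d(X)\ \text{ for all }X\subseteq U\setminus S_i.
\end{equation}
For $i=L$, this follows from \eqref{eq:conn}. Run \textsc{Wrap}$(U\setminus S_i,S_{i-1})$ for $i=1,\dots,L$. Since $X^*$ meets $S_0$ and avoids $S_L$, there is an $i$ for which it meets $S_{i-1}$ and avoids $S_i$. By Lemma~\ref{lem:wrap}, if $\mu<2$ then the best reported set is a minimizer. If no reported set has $d(Y)<2$, then $\mu\ge2$.

In every call, $\psi(Y)\le\psi(\emptyset)=0$. So $d(Y)\le2|T|$, and \eqref{eq:S} gives $\vol(Y)\le2^{i+1}K|T|$. The terminal sets at one depth of the recursion are disjoint subsets of $S_{i-1}$. Hence the flows at the next depth have total size $\Oh(2^iK|S_{i-1}|)=\Oh(mL^{10})$. There are $\Oh(L)$ depths and $L$ values of $i$.
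\end{proof}

\paragraph*{Algorithm:} If some vertices are unreachable from $r$, they form a set with $d=0$. Otherwise let $g_0$ be the largest number such that $r$ reaches every vertex through edges of capacity at least $g_0$. It is found by binary search over the sorted capacities. Clearly $\mu\ge g_0$. The vertices that $r$ cannot reach through edges of capacity greater than $g_0$ show that $\mu\le mg_0$.

For $g=g_0,2g_0,4g_0,\dots$, apply Lemma~\ref{lem:round} to the capacities $c/g$ until it finds a minimizer. Each unsuccessful run certifies the hypothesis of the next, and there are $\Oh(L)$ runs. The complement of the minimizer is a least capacity cut containing $r$. Running the algorithm on the reversed graph gives a least capacity cut avoiding $r$. The better of the two is a global mincut.

\paragraph*{Running Time:} The flows have total size $\Oh(mL^{13})$. For polynomially bounded integer capacities, round $g_0$ down to a power of two. The parameters $\theta,\phi,\beta,\kappa,\eta_j$ are powers of two as well. Every weight is then a multiple of $1/g$. With integral maximum flows, every supply, demand, and capacity is a polynomially bounded multiple of $2^{-L}\phi/g$. So Theorem~\ref{thm:flow} gives total time $m^{1+o(1)}$. This completes the proof of Theorem~\ref{thm:global}.

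\section{Computing a Second (s,t)-mincut}\label{app:second}
The case distinction in the next lemma, and the treatment of case (a), follow \cite{VY,BBR}. Case (b) is the correction.

\begin{lemma}\label{lem:positive}
Let $H$ be a directed graph with positive capacities and at least one edge. Let $\D$ be its DAG of SCCs, with parallel edges merged. The least positive capacity of a vertex set in $H$ is the minimum of
\begin{enumerate}[label=(\alph*)]
\item the global mincut capacities of the SCCs with at least two vertices, and
\item the capacities of the essential edges of $\D$.
\end{enumerate}
Given a mincut or an edge attaining this minimum, a set of that capacity can be built in linear time.
\end{lemma}
\begin{proof}
Let $c_H(C)>0$. If $C$ splits an SCC, then $c_H(C)$ is at least the global mincut capacity of that SCC. Otherwise $C$ is a union of nodes, and some edge $(u,v)$ of $\D$ leaves it. A longest path from $u$ to $v$ consists of essential edges, and one of them leaves $C$.

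Conversely, let $B$ be a global mincut of an SCC $Q$. Add to $B$ all vertices outside $Q$ that are reachable from $Q$. The edges leaving the resulting set are exactly those from $B$ to $Q\setminus B$, and their capacity is positive. For an essential edge $e=(u,v)$, take the nodes reachable from $u$ in $\D-e$. This set excludes $v$, and $e$ is the only edge leaving it.
\end{proof}

The SCCs of the graph $H$ of Section~\ref{sec:prelim} have $\Oh(m)$ edges in total. So Lemmas~\ref{lem:H} and~\ref{lem:positive} and Theorem~\ref{thm:global} prove Theorem~\ref{thm:second}(1).

For Theorem~\ref{thm:second}(2), we find all essential edges by known methods. The transitive reduction of a DAG can be computed in $n^{\omega+o(1)}$ time \cite{AGU}. Alternatively, we use paths as in \cite{FRS,Sim}. By Dilworth's theorem, $\tau$ paths cover the nodes of $\D$. Repeatedly choosing a path with the most uncovered nodes therefore gives a cover by $\Oh(\tau\log n)$ paths, each found in $\Oh(m)$ time.

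For each path $P$ of the cover, process the nodes in reverse topological order. For every node $u$, compute the first node of $P$ that $u$ reaches using at least one edge, and the first that it reaches using at least two. This takes $\Oh(m)$ time. An edge $(u,v)$ with $v\in P$ is inessential exactly when the latter node exists and is $v$ or precedes $v$. Interleaving the two methods gives the stated time. Finally, distinct subsets of an antichain reach distinct sets of nodes, and each such set has capacity zero. By Lemma~\ref{lem:H}, $2^\tau\le N+2$.

For Theorem~\ref{thm:second}(3), add isolated vertices $s$ and $t$ to the given DAG, so that $\lambda=0$. By Lemma~\ref{lem:positive} and its proof, a second $(s,t)$-mincut has the capacity of a lightest essential edge, and some essential edge leaves it. That edge is therefore the only one leaving it, and is a lightest essential edge. This completes the proof of Theorem~\ref{thm:second}.

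\section{Lower Bound for Second (s,t)-mincut}\label{app:lower}
A \emph{branching program} of length $T$ and width $J$ has $J$ states, some initial and some accepting. Step $j\in\{0,\dots,T-1\}$ reads a fixed Boolean variable and updates the state by a fixed function of the state and the value read. An assignment is \emph{accepted} if the run from some initial state ends in an accepting state. The program is \emph{deterministic} if it has one initial state, and its size is $TJ$. A CNF formula is a deterministic program of width $3$.

\subsection{Simulating a Branching Program by a DAG}
All intervals below consist of integers. Fix integers $k,D,R$ and a box $P\subseteq\mathbb Z^{k+1}$. For $v\in[0,D)^k$, put $\sigma(v)=(v_1,\dots,v_k,\|v\|^2)$. Let $\Pi'$ be a program of length $T$ and width $J$, and let $\Omega=P+\bigl([0,TD]^k\times[0,kTD^2]\bigr)$.

Each pair $(p,v)\in P\times[0,D)^k$ encodes an assignment, as follows. Every variable of $\Pi'$ is a specified binary digit of $\xi\bmod q$, where $\xi$ is a specified coordinate of $p$ or $v$, and $q\le R$ is a specified modulus.

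Consider the variable read at step $j$, and let $x=p+j\sigma(v)$. Its coordinate $\xi$ equals $v_i$, or $x_i-jv_i$, or $x_{k+1}-j\|v\|^2$. In every case,
\begin{equation}\label{eq:xi}
\xi=\chi_0(x)+\chi_1(v_1)+\dots+\chi_k(v_k)
\end{equation}
for explicit functions $\chi_0,\dots,\chi_k$ that depend only on $j$.

\paragraph*{Construction of $\Gamma$:} The vertices are $\mathrm{in}(x)$, $\mathrm{out}(x)$, $[j,x,\pi]$ for $0\le j\le T$, and $[j,i,x,\pi,\rho]$ for $0\le j<T$ and $0\le i\le k$. Here $x\in\Omega$, $\pi$ is a state, and $\rho$ is a residue modulo the modulus of step $j$. Let $e_1,\dots,e_{k+1}$ be the unit vectors. The following edges have capacity $2$, and are present whenever both endpoints exist.
\begin{itemize}
\item $\mathrm{in}(x)\to[0,x,\pi]$ for initial $\pi$, and $[T,x,\pi]\to\mathrm{out}(x)$ for accepting $\pi$.
\item $[j,x,\pi]\to[j,0,x,\pi,\chi_0(x)]$.
\item $[j,i-1,x,\pi,\rho]\to[j,i,\,x+ue_i+u^2e_{k+1},\,\pi,\,\rho+\chi_i(u)]$ for $1\le i\le k$ and $u\in[0,D)$.
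\item $[j,k,x,\pi,\rho]\to[j+1,x,\pi']$, where step $j$ moves $\pi$ to $\pi'$ on reading the specified digit of $\rho$.
\end{itemize}
For each pair $(p,v)$, add a \emph{query edge} $\mathrm{in}(p)\to\mathrm{out}(p+T\sigma(v))$ of capacity $1$. Finally, add isolated vertices $s$ and $t$. Then $\lambda=0$ and the zero flow is maximum. The graph $\Gamma$ is a DAG without parallel edges. It can be built in time near-linear in its size, which is
\begin{equation}\label{eq:size}
\Oh\bigl(kT\,|\Omega|\,JRD+|P|D^k\bigr).
\end{equation}

\begin{lemma}\label{lem:sim}
$\Gamma$ has an $(s,t)$-cut of capacity $\lambda+1$ if and only if $\Pi'$ rejects the assignment encoded by some pair $(p,v)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:positive}, such a cut exists if and only if some query edge is essential. Consider a path from $\mathrm{in}(p)$ to $\mathrm{out}(p+T\sigma(v))$ other than the query edge. It passes through all $T$ steps, and in step $j$ its position moves by $\sigma(v^{(j)})$ for some $v^{(j)}\in[0,D)^k$. Hence $\sum_jv^{(j)}=Tv$ and $\sum_j\|v^{(j)}\|^2=T\|v\|^2$. It follows that $\sum_j\|v^{(j)}-v\|^2=0$, so every $v^{(j)}$ equals $v$.

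Thus step $j$ starts at position $p+j\sigma(v)$, and by \eqref{eq:xi} it reads the correct value. So the path traces an accepting run on the assignment of $(p,v)$. Conversely, every accepting run gives such a path, whose positions stay in $\Omega$. The query edge is therefore essential exactly when its assignment is rejected.
\end{proof}

\subsection{Choosing the Parameters}
We may assume that $\gamma\ge1$ and that $\nu$ is large.

\paragraph*{Satisfiability:} Let $h=\lceil\sqrt{\nu/18}\,\rceil$, and pad $\Pi$ to $18h^2$ variables. Take
\[
k=3,\qquad R=2^{h+1},\qquad D=R^h,\qquad P=[0,D^3)^3\times[0,D^4).
\]
By the prime number theorem, there are distinct primes $q_1,\dots,q_{4h}$ in $[2^h,2^{h+1})$. A coordinate with range $[0,D^i)$ encodes $ih^2$ variables, namely the $h$ lowest digits of its residues modulo $q_1,\dots,q_{ih}$. The product of these primes is at most $D^i$. So by the Chinese remainder theorem, the pairs $(p,v)$ encode every assignment to $(9+4+3)h^2=16h^2$ variables.

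Let $\Pi'$ run $\Pi$ once for each of the $2^{2h^2}\le D^2$ settings of the other variables, one run after another. If some run accepts, $\Pi'$ moves to a permanent rejecting state. All its other states are accepting. Then $\Pi'$ rejects some assignment if and only if $\Pi$ is satisfiable.

We have $T\le D^2\nu^{\Oh(1)}$, $J=\nu^{\Oh(1)}$, and $|\Omega|\le D^{13}\nu^{\Oh(1)}$. By \eqref{eq:size}, $\Gamma$ has size at most $D^{16}R\,\nu^{\Oh(1)}=2^{8\nu/9+o(\nu)}$. Lemma~\ref{lem:sim} now proves item 1 of Theorem~\ref{thm:lower}.

\paragraph*{Two quantifiers:} Let $h=\lceil\sqrt{\nu/3}\,\rceil$, and take
\[
k=h,\qquad D=R=2^h,\qquad P=[0,D)^k\times\{0\}.
\]
The $2h^2$ binary digits of $p_1,\dots,p_k,v_1,\dots,v_k$ encode the universal variables, after padding. The program $\Pi'$ simulates $\Pi$ while keeping the existential variables in its state, with one initial state for each of their settings. Then $\Pi'$ rejects some assignment if and only if the sentence is false.

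We have $T=\nu^{\Oh(1)}$, $J=2^{\nu/3}\nu^{\Oh(1)}$, and $|\Omega|=2^{h^2+\Oh(h\log\nu)}$. By \eqref{eq:size}, $\Gamma$ has size $2^{2\nu/3+o(\nu)}$. Lemma~\ref{lem:sim} now proves item 2.

\paragraph*{Undirected graphs:} For a vertex $x$ of $\Gamma$, let $\Delta(x)$ be its outgoing capacity minus its incoming capacity. Forget the edge directions. Join $x$ to $t$ with capacity $\Delta(x)$ if $\Delta(x)>0$, and to $s$ with capacity $-\Delta(x)$ if $\Delta(x)<0$.

Let $C$ be an $(s,t)$-cut, and let $c(C)$ and $d(C)$ refer to $\Gamma$. The old edges contribute $c(C)+d(C)$ to its new capacity. The new edges contribute a constant independent of $C$, plus $\sum_{x\in C}\Delta(x)=c(C)-d(C)$. So the new capacity is $2c(C)$ plus a constant, and both graphs have the same second $(s,t)$-mincuts. This completes the proof of Theorem~\ref{thm:lower}.

\end{document}
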